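\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Qbar}{\overline{\bb{Q}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Weights of unitary local systems]{The weights of unitary local systems\\ on a logarithmic scheme}
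\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the parabolic weights of the unitary local systems of a given rank on a complex variety, or on a fine saturated log scheme, form a finite union of rational polytopes. Moreover the moduli spaces are constant along the cells of a finite rational decomposition of the space of weights. This holds in every dimension, with arbitrary singularities, and for every compact Lie group. On smooth quasi-projective varieties we extend the first statement to real reductive groups, and we show that a single root stack accounts for all flat parabolic bundles of a given rank with real weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to describe how moduli spaces of unitary local systems, and of the corresponding parabolic bundles, depend on the weights, on a log scheme of any dimension.

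On a curve with marked points the answer is classical. By the theorem of Mehta and Seshadri (\cite{MS}), polystable parabolic bundles of degree zero correspond to unitary representations of the fundamental group of the open curve, and the weights are the arguments of the eigenvalues of the local monodromies. The space of weights is cut by finitely many rational walls, and the moduli space changes only at a wall (\cite{BH}). In genus zero, deciding whether the moduli space is non-empty is the multiplicative Horn problem. For $\mathrm{SU}(n)$ its solution is a rational polytope, computed by Agnihotri and Woodward and by Belkale (\cite{AW,Bel}), and Meinrenken and Woodward (\cite{MW}) showed that one gets a polytope for every simply connected compact group.

Moduli spaces of parabolic sheaves in higher dimension were constructed by Maruyama and Yokogawa (\cite{MY}) for fixed rational weights. Talpo (\cite{Tal}) extended the construction to polarized log schemes and, in the simplicial case, let the rational weights vary. The resulting space has infinitely many components, and he asks which invariants could be fixed to obtain something of finite type (\cite[Section 4.3.1]{Tal}). Local systems, moreover, have real weights, which live on the Kato--Nakayama space rather than on a root stack (\cite{Tal2}). One would like to know which real weights occur, whether anything is lost by using only rational ones, and whether finitely many suffice.

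In dimension greater than one the first question has been answered in rank one, and for rank one twists of a fixed local system, by the polytopes of Libgober and Budur (\cite{Lib,Bud}). In arbitrary rank the closest result that we know of is due to Esnault and Kerz (\cite{EK}, see also \cite{BLW}): on a normal variety, the local systems with quasi-unipotent monodromy at infinity are Zariski dense among all complex local systems. This does not control the unitary ones, which form a real algebraic set that could lie entirely in the singular locus of the representation scheme. A priori their eigenvalues form just a semialgebraic set, and for a general finitely presented group this set is indeed curved (Example \ref{knot}).

We answer the three questions for local systems of every rank and in every dimension. Let $X$ be a connected separated fine saturated log scheme of finite type over $\bb{C}$, and let $\Gamma$ be the fundamental group of its Kato--Nakayama space $X_{\log}$. Fix finitely many local monodromy groups $\iota_j\colon I_j\to\Gamma$ (Definition \ref{def.local}). The basic example is that of a smooth variety with a simple normal crossing divisor $D$, where $\Gamma=\pi_1(X\setminus D)$ and $I_j=\bb{Z}$ is generated by a loop around a component of $D$. For a compact Lie group $K$ with maximal torus $S_c$, the \emph{space of weights} is the compact torus
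$$
T_c=\prod_j\Hom(I_j,S_c)\simeq(\bb{R}/\bb{Z})^d .
$$
For $t=(t_j)\in T_c$ let $R_t$ be the space of homomorphisms $\rho\colon\Gamma\to K$ such that $\rho\circ\iota_j$ is conjugate to $t_j$ for all $j$.

\begin{thm*}[Theorem \ref{thm.compact} and Corollary \ref{cor.dense}]
There is a partition of $T_c$ into finitely many relatively open rational polytopes, over each of which the family $\{R_t\}$ is $K$-equivariantly and real-analytically trivial. In particular the set of weights $t$ for which $R_t$ is non-empty is a finite union of closed rational polytopes.

Moreover the representations with finite image on each $I_j$ are dense in $\Hom(\Gamma,K)$ for the Euclidean topology.
\end{thm*}

The trivializations also preserve the dimensions of the cohomology groups. The shape of the set of weights cannot be restricted further: up to scaling, every finite union of rational polytopes appears as an open and closed piece of such a set (Proposition \ref{universal}). In particular convexity fails.

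For parabolic bundles we obtain the following finiteness statement. Call a parabolic bundle \emph{flat} if it is slope polystable with vanishing parabolic characteristic numbers, and call \emph{quasi-parabolic bundle} what remains after forgetting the weights.

\begin{thm*}[Theorem \ref{thm.parabolic}]
Let $X$ be a smooth complex projective variety with a simple normal crossing divisor, and fix a rank $n$. The space of real weights has a partition into finitely many relatively open rational polytopes, such that the set of quasi-parabolic bundles which are flat for a weight $t$ depends only on the polytope containing $t$.

These quasi-parabolic bundles form a bounded family, and there is an integer $N$ such that each of them underlies a flat bundle on the root stack $\sqrt[N]{X}$.
\end{thm*}

Thus for flat bundles the failure of finite type in \cite{Tal} comes only from repeating finitely many moduli problems with different weights. We make no claim about semi-stable sheaves with other Chern classes.

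Finally we consider non-compact groups. For $\mathrm{PU}(n,1)$ and the sphere with three punctures, polytopes of elliptic classes were studied in \cite{FW,MZ}.

\begin{thm*}[Theorem \ref{thm.real}]
Let $X$ be a smooth complex projective variety with a simple normal crossing divisor $D$, and let $G(\bb{R})\subseteq\mathrm{U}(p,q)$ be a real reductive algebraic group. Among the tuples of complex numbers of modulus one, those that occur as the local monodromy eigenvalues of a representation $\pi_1(X\setminus D)\to G(\bb{R})$ form a finite union of closed rational polytopes.
\end{thm*}

On a curve the walls are explained by Poincar\'e duality, which shows that a local system can be obstructed only if it has extra automorphisms. There is no such argument in higher dimension, and our proof is arithmetic. We show that a constant vector field on the complex torus of weights lifts to the scheme of representations, provided that it is tangent to those members of a fixed finite set of torsion cosets that pass through the given weight (Theorem \ref{thm.lift}). The infinite root stack provides a Galois automorphism of the profinite completion of $\Gamma$. Its logarithm is an $\ell$-adic vector field which moves an eigenvalue $\lambda$ with speed $\lambda\log\lambda$. Since liftability is a linear condition with algebraic coefficients, the Baker--Brumer theorem turns this single transcendental vector field into a whole rational space of algebraic ones. These can be transported to $\bb{R}$ and integrated. The method does not produce explicit inequalities.

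The use of the Galois action on local monodromy goes back to Grothendieck's proof of the monodromy theorem, and it was applied to character varieties in \cite{EK}. The interpolation of the iterates of an $\ell$-adic automorphism is a standard device (\cite{Poo}), and $\ell$-adic dynamics was used on spaces of representations by Litt (\cite{Lit}). Transcendence theory was used to find torsion cosets of rank one local systems by Simpson (\cite{Sim93}). The proof of the third theorem also uses the rescaling of the Higgs field, as developed by Simpson and Mochizuki (\cite{Sim90,Moc06}).

\subsection*{Description of contents}

Section \ref{sec.prelim} collects preliminaries on Kato--Nakayama spaces, explains the Galois action (\ref{sec.galois}), and introduces the scheme of representations with weights (\ref{sec.scheme}).

Section \ref{sec.lift} contains the proof of the lifting theorem. We construct the $\ell$-adic vector field in \ref{sec.log}, and pass from it to algebraic vector fields in \ref{sec.baker}.

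In Section \ref{sec.moduli} we draw the consequences for compact groups (\ref{sec.compact}), parabolic bundles (\ref{sec.parabolic}) and real reductive groups (\ref{sec.real}). We end with examples showing that the results are sharp (\ref{sec.examples}).

\subsection*{Notations and conventions}

Log schemes are fine and saturated (fs), separated and of finite type over $\bb{C}$. For charts $P\to\Div(X)$, root stacks and parabolic sheaves we follow \cite{BV,TV}. The profinite completion of a group $\Gamma$ is denoted by $\widehat\Gamma$.

A \emph{torsion coset} in an algebraic torus is a translate of a subtorus by a point of finite order. A \emph{cell} in $(\bb{R}/\bb{Z})^d$ is the image of a relatively open convex polytope with rational vertices that is contained in $[0,1)^d$. A \emph{rational decomposition} is a partition of $(\bb{R}/\bb{Z})^d$ into finitely many cells. A \emph{rational polyhedron} is a closed subset which is a finite union of cells, or equivalently the image of a finite union of compact rational polytopes in $\bb{R}^d$.

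The $\ell$-adic logarithm is extended to all $\ell$-adic units as a homomorphism, so that its kernel consists of the roots of unity.

\section{Local systems on a logarithmic scheme}\label{sec.prelim}

\subsection{Local monodromy}

Let $X$ be a connected fs log scheme. The Kato--Nakayama space $X_{\log}$ (\cite{KN}) has a proper map to $X(\bb{C})$, whose fiber over $x$ is a torsor under the torus $\Hom(\overline{M}^{\mathrm{gp}}_x,S^1)$. It is a locally compact Hausdorff space, glued from finitely many open semialgebraic sets. Hence it is homeomorphic to a semialgebraic set (\cite{Rob}), and it has the homotopy type of a finite CW complex. We set $\Gamma=\pi_1(X_{\log})$.

\begin{definition}\label{def.local}
A \emph{local monodromy group} is a homomorphism $\iota\colon I\to\Gamma$, defined up to conjugation, of one of the following two kinds.
\begin{itemize}
\item The group $I$ is a sublattice of the fundamental group $\Hom(\overline{M}^{\mathrm{gp}}_x,\bb{Z})$ of the fiber over a point $x\in X(\bb{C})$.
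\item The group $I=\bb{Z}$ is generated by a loop around a puncture of a smooth algebraic curve $Y$, and $\iota$ is induced by a morphism from $Y$ to the open subscheme of $X$ where the log structure is trivial.
\end{itemize}
\end{definition}

The second kind allows us to treat an arbitrary singular variety, with the trivial log structure and without choosing a compactification. From now on we fix local monodromy groups $\iota_j\colon I_j\to\Gamma$ for $j=1,\dots,m$.

\subsection{The Galois action}\label{sec.galois}

The only input from algebraic geometry in the proof of the lifting theorem is the following statement, which is well known for smooth varieties.

\begin{prop}\label{galois}
There are an automorphism $\sigma$ of $\widehat\Gamma$, elements $c_j\in\widehat\Gamma$ and a unit $a=(a_\ell)_\ell\in\widehat{\bb{Z}}^\times$ such that:
\begin{enumerate}
\item $a_\ell\in\bb{Z}_\ell^\times$ has infinite order for every prime $\ell$;
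\item $\sigma(\iota_j(\gamma))=c_j\,\iota_j(\gamma)^a\,c_j^{-1}$ for all $j$ and all $\gamma\in I_j$;
\item if $O$ is the ring of integers of a finite extension $L$ of $\bb{Q}_\ell$ and $\rho\colon\widehat\Gamma\to\GL_n(O)$ is continuous, then the $L$-local systems on $X_{\log}$ defined by $\rho$ and $\rho\circ\sigma$ have the same Betti numbers.
\end{enumerate}
\end{prop}

\begin{proof}
The main comparison theorem of \cite{CSST} says that the profinite completion of $X_{\log}$ is canonically equivalent to the profinite \'etale homotopy type of the pro-stack $\sqrt[\infty]{X}=\{\sqrt[N]{X}\}_N$. In particular $\widehat\Gamma=\varprojlim_N\pi_1^{\text{\'et}}(\sqrt[N]{X})$, and the cohomology of $X_{\log}$ with finite local coefficients is the direct limit of the corresponding \'etale cohomology groups of the root stacks. Applied to a point $x$ with the induced log structure, this identifies the completed fundamental group of the fiber with $\varprojlim_N\Hom(\overline{M}_x^{\mathrm{gp}},\mu_N)$.

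Choose a finitely generated subfield $k\subseteq\bb{C}$ over which $X$ and the points, curves and punctures in Definition \ref{def.local} are defined, and over which the monoids $\overline{M}_x$ at these points are constant. An automorphism $\tau$ of $\bb{C}$ over $k$ induces compatible automorphisms of all these objects and of their root stacks. Thus it induces an outer automorphism of $\widehat\Gamma$, of which we choose a representative $\sigma$.

On $\varprojlim_N\Hom(\overline{M}_x^{\mathrm{gp}},\mu_N)$ the automorphism $\tau$ acts as multiplication by the value $a$ of the cyclotomic character. This gives (2) for groups of the first kind. For those of the second kind, apply the same remark to the smooth compactification of $Y$ with its divisorial log structure, whose infinite root stack has the same \'etale fundamental group as $Y$. The cyclotomic character of $k$ has open image in $\widehat{\bb{Z}}^\times$, so we can choose $\tau$ such that (1) holds.

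Finally, $\tau$ gives isomorphisms $H^i(X_{\log},V)\simeq H^i(X_{\log},\sigma^*V)$ that are functorial in the finite $\widehat\Gamma$-module $V$. Since $X_{\log}$ has the homotopy type of a finite complex, (3) follows by taking the limit over the modules $V=(O/\ell^e)^n$.
\end{proof}

Note that every positive power $\sigma^e$ has the same properties, with $a^e$ in place of $a$.

\subsection{Representations with weights}\label{sec.scheme}

Let $G\subseteq G'\subseteq\GL_n$ be algebraic groups over $\Qbar$, and let $S\subseteq G'$ be a torus. Representations will take values in $G$, and their local monodromy will be recorded up to conjugation in $G'$. In the applications $G'$ is either $G$ or $\GL_n$. The \emph{torus of weights} is
$$
T=\prod_j\Hom(I_j,S).
$$
We fix a basis $\lambda_1,\dots,\lambda_d$ of its characters, and use it to identify $\mf{t}=\Lie T$ with $\Qbar^{\,d}$. We also fix a basis $\mathbf{e}_j$ of each lattice $I_j$, say of cardinality $r_j$.

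\begin{definition}
We denote by $R=\spec A$ the closed subscheme of $\Hom(\Gamma,G)\times T$ of pairs $(\rho,t)$ such that
\begin{equation}\label{equations}
f(\rho(\iota_j\mathbf{e}_j))=f(t_j(\mathbf{e}_j))
\end{equation}
for all $j$ and all regular functions $f$ on $(G')^{r_j}$ that are invariant under simultaneous conjugation by $G'$. The projection $w\colon R\to T$ is the \emph{weight map}.
\end{definition}

For example, if $G'=\GL_n$, $S$ is the diagonal torus and $I_j=\bb{Z}$, then \eqref{equations} says that $t_j$ lists the eigenvalues of the local monodromy. The scheme $R$ is of finite type over $\Qbar$, and need not be reduced.

The cohomology of the universal local system is computed by a bounded complex of finite free $A$-modules. Consequently the \emph{jump loci}
$$
\{\dim H^i(X_{\log},\rho)\geq b\}\qquad\text{and}\qquad\{\dim H^i(X_{\log},\rho^\vee)\geq b\}
$$
are finitely many closed subsets of $R$. We denote their radical ideals by $\mf{a}_\nu\subseteq A$.

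\section{Lifting vector fields along the weight map}\label{sec.lift}

\subsection{The obstruction module}

Let $\Theta$ be the $A$-module of $\Qbar$-derivations of $A$ that preserve all the ideals $\mf{a}_\nu$, and consider the $A$-linear map
$$
dw\colon\Theta\to\mf{t}\otimes A,\qquad \partial\mapsto(\partial\lambda_1/\lambda_1,\dots,\partial\lambda_d/\lambda_d).
$$
Its cokernel $M$ is a finitely generated $A$-module. For $v\in\mf{t}$, the class $[v]\in M$ of $v\otimes 1$ is the obstruction to lifting the invariant vector field $v$ to $R$.

We will use that $\Theta$ is the kernel of
$$
\Hom_A(\Omega_A,A)\to\bigoplus_\nu\Hom_A(\mf{a}_\nu,A/\mf{a}_\nu).
$$
Hence, for a flat $A$-algebra $A'$, the module $\Theta\otimes_AA'$ consists of the derivations $A\to A'$ that send each $\mf{a}_\nu$ into $\mf{a}_\nu A'$. In particular $\Theta$ and $M$ commute with extension of the ground field.

Here is the result of this section.

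\begin{thm}\label{thm.lift}
There is a finite set $\mc{F}$ of torsion cosets in $T$ with the following property. Let $v\in\mf{t}_{\bb{C}}$, and let $u$ be a regular function on $T_{\bb{C}}$ that vanishes on every $F\in\mc{F}$ to which $v$ is not tangent. Then there are $e\geq 0$ and $\partial\in\Theta_{\bb{C}}$ with $dw(\partial)=u^ev$.
\end{thm}

The theorem will follow from a statement about a single algebraic point.

\begin{prop}\label{pointwise}
Let $p=(\rho,t)\in R(\Qbar)$, and let $H_t\subseteq T$ be the Zariski closure of the group generated by $t$. Then $[v]$ vanishes in the localization $M_p$ for every $v\in\Lie H_t$.
\end{prop}

\subsection{The logarithm of the Galois automorphism}\label{sec.log}

Embed $R$ as a closed subscheme of an affine space. As coordinates $x=(x_1,\dots,x_q)$ we use the functions $\lambda_i^{\pm1}$ and the entries of the matrices $\rho(\gamma)$, for $\gamma$ in a finite symmetric generating set of $\Gamma$.

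Fix $p\in R(\Qbar)$, and choose a number field $k$ over which the groups, the characters $\lambda_i$, the ideals $\mf{a}_\nu$ and the point $p$ are defined. Until the end of the proof of Proposition \ref{pointwise} we regard $A$, $\mf{t}$ and $M$ as defined over $k$. Let $\mf{m}\subseteq A$ be the maximal ideal of $p$, and let
$$
\eta_i=\log\bigl(\lambda_i/\lambda_i(p)\bigr)
$$
be the formal logarithm, an element of the $\mf{m}$-adic completion of $A$.

\begin{lemma}\label{derivation}
Let $L\supseteq\bb{Q}_\ell$ be the completion of $k$ at a finite place where the coordinates $x(p)$ are integral, and let $\widehat{\mc{O}}$ be the completed local ring of $R_L$ at $p$. Then there is a $k$-derivation $\partial\colon A\to\widehat{\mc{O}}$ with $\partial(\mf{a}_\nu)\subseteq\mf{a}_\nu\widehat{\mc{O}}$ for all $\nu$, and
$$
\partial\lambda_i/\lambda_i=\log\lambda_i(p)+\eta_i\qquad(i=1,\dots,d),
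$$
where $\log\lambda_i(p)\in L$ is the $\ell$-adic logarithm.
\end{lemma}

\begin{proof}
Let $O$ be the ring of integers of $L$, and substitute $x=x(p)+\ell y$. Let $B$ be the quotient of the Tate algebra $L\langle y\rangle$ by the equations of $R$, so that $B$ is the affinoid algebra of a closed ball around $p$ in $R_L$. Let $B^+\subseteq B$ be the image of $O\langle y\rangle$. This ring is $\ell$-adically complete and torsion-free, and $B=B^+[1/\ell]$. The completed local rings of $B$ at maximal ideals are those of $R_L$ at the corresponding points.

We have a universal pair $(\rho_B,t_B)$, with $\rho_B\colon\Gamma\to\GL_n(B^+)$. Modulo $\ell$ the representation $\rho_B$ agrees with the one given by $p$, so it has finite image. For every $e\geq1$ the kernel of $\GL_n(B^+/\ell^e)\to\GL_n(B^+/\ell)$ is nilpotent of finite exponent, so its finitely generated subgroups are finite. As $\Gamma$ is finitely generated, it follows that $\rho_B$ has finite image modulo every power of $\ell$. Therefore it extends to a continuous homomorphism $\rho_B\colon\widehat\Gamma\to\GL_n(B^+)$, whose image lies in $G(B)$ by continuity. In the same way the powers $\lambda_i^b\in B^+$ are defined for all $b\in\widehat{\bb{Z}}$.

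Let $\sigma$ and $a$ be as in Proposition \ref{galois}. There are only finitely many continuous homomorphisms from $\widehat\Gamma$ to a given finite group. After replacing $\sigma$ by a power, we can therefore assume that
\begin{equation}\label{congruence}
\rho_B\circ\sigma\equiv\rho_B\quad\text{and}\quad\lambda_i^a\equiv\lambda_i\pmod{\ell^3B^+},\qquad a_\ell\equiv1\pmod{\ell^2}.
\end{equation}

Let us check that $(\rho_B\circ\sigma,t_B^a)$ is a $B$-point of $R$. If $f$ is an invariant function on $(G')^{r_j}$ and $b$ is an integer, then $(g_1,\dots,g_{r_j})\mapsto f(g_1^b,\dots,g_{r_j}^b)$ is invariant as well. So \eqref{equations} gives $f(\rho_B(\iota_j\mathbf{e}_j)^b)=f(t_{B,j}(\mathbf{e}_j)^b)$ for all $b\in\bb{Z}$, and by continuity for $b=a$. By Proposition \ref{galois}(2), the tuple $\rho_B(\sigma(\iota_j\mathbf{e}_j))$ is conjugate to $\rho_B(\iota_j\mathbf{e}_j)^a$ by $\rho_B(c_j)\in G(B)$. Hence the new pair satisfies \eqref{equations}.

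By \eqref{congruence}, the coordinates of this point are $x(p)+\ell y'$ with $y'\equiv y$ modulo $\ell^2B^+$. The substitution $y\mapsto y'$ thus defines a continuous $L$-algebra endomorphism $s$ of $B$, with $(s-1)B^+\subseteq\ell^2B^+$. The series
$$
\partial_0=\log s=\sum_{e\geq1}\frac{(-1)^{e-1}}{e}(s-1)^e
$$
converges to a continuous operator on $B$. Since $s^b=\exp(b\partial_0)$ for positive integers $b$, we have $\partial_0=\lim_{e\to\infty}(s^{\ell^e}-1)/\ell^e$. As $s^{\ell^e}$ is multiplicative and tends to the identity, $\partial_0$ is a derivation.

Define $\log\lambda_i\in B$ as $b^{-1}\log(\lambda_i^b)$, for a positive integer $b$ with $\lambda_i^b\equiv1$ modulo $\ell^2B^+$. From $s(\lambda_i)=\lambda_i^a$ we get $s(\log\lambda_i)=a_\ell\log\lambda_i$, and hence
$$
\partial_0\lambda_i/\lambda_i=\partial_0(\log\lambda_i)=\log(a_\ell)\cdot\log\lambda_i .
$$
The image of $\log\lambda_i$ in $\widehat{\mc{O}}$ is $\log\lambda_i(p)+\eta_i$, as one sees in the finite-dimensional quotients $B/\mf{m}^eB$.

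It remains to deal with the ideals. On the points of the ball with values in finite extensions of $L$, the map $s$ acts by $(\rho',t')\mapsto(\rho'\circ\sigma,t'^a)$, so it preserves the jump loci by Proposition \ref{galois}(3). The affinoid algebra $B/\mf{a}_\nu B$ is Jacobson, and it is reduced because its completed local rings are those of a reduced scheme of finite type over $L$. It follows that $s(\mf{a}_\nu B)\subseteq\mf{a}_\nu B$. Ideals of $B$ are closed, so $\partial_0$ preserves $\mf{a}_\nu B$ too.

Since $a_\ell$ has infinite order, $\log a_\ell\neq0$. We take for $\partial$ the composite of $\partial_0/\log a_\ell$ with the maps $A\to B$ and $B\to\widehat{\mc{O}}$.
\end{proof}

\subsection{From $\ell$-adic to algebraic vector fields}\label{sec.baker}

We need the $\ell$-adic version of Baker's theorem.

\begin{thm}[{Brumer, \cite{Bru}}]\label{brumer}
Let $\beta_1,\dots,\beta_r\in\Qbar_\ell$ be $\ell$-adic units that are algebraic over $\bb{Q}$. If $\log\beta_1,\dots,\log\beta_r$ are linearly independent over $\bb{Q}$, then they are linearly independent over $\Qbar$.
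\end{thm}

Applying this to a maximal independent subset, we see that the linear relations with algebraic coefficients among logarithms of algebraic $\ell$-adic units are spanned by the relations with integer coefficients.

\begin{proof}[Proof of Proposition \ref{pointwise}]
Write $\eta=(\eta_1,\dots,\eta_d)$, and for $e\geq1$ consider the set
$$
\Lambda_e=\{c\in\mf{t}\mid[c+\eta]=0\text{ in }M/\mf{m}^eM\}.
$$
It is the set of solutions of a finite system of inhomogeneous linear equations with coefficients in $k$. By Lemma \ref{derivation} and flatness of $\widehat{\mc{O}}$ over $A$, for almost all finite places of $k$ the vector
$$
c_L=(\log\lambda_1(p),\dots,\log\lambda_d(p))\in L^d
$$
solves all these systems. Therefore the $\Lambda_e$ form a decreasing sequence of non-empty affine subspaces of $\mf{t}$. It stabilizes to some $\Lambda$, and $c_L$ is an $L$-point of $\Lambda$. By Krull's intersection theorem, the vector space parallel to $\Lambda$ is the kernel of $\mf{t}\to M_p$. So it is enough to prove that $\Lie H_t\subseteq\Lambda$.

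Let $b_0+\sum_ib_ic_i$ be an affine function with coefficients in $k$ that vanishes on $\Lambda$. For almost all places we have
$$
b_0+\sum_ib_i\log\lambda_i(p)=0\quad\text{in }L.
$$
If $\ell$ is odd and $L/\bb{Q}_\ell$ is unramified, the logarithm of any unit lies in $\ell O$. If in addition the $b_i$ are integral, we find that $b_0\in\ell O$. This happens for infinitely many $\ell$, so $b_0=0$.

Now fix one such place. By Theorem \ref{brumer}, the vector $(b_1,\dots,b_d)$ is a linear combination of integer vectors $(n_i)$ with $\sum_in_i\log\lambda_i(p)=0$. For such a vector the character $\prod_i\lambda_i^{n_i}$ takes a root of unity as its value at $t$, so its differential vanishes on $\Lie H_t$. Thus our affine function vanishes on $\Lie H_t$, as we had to show.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lift}]
We work over $\Qbar$ again. A primary decomposition of the zero submodule gives an injection
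$$
M\hookrightarrow\bigoplus_ZM_Z,
$$
where $Z$ ranges over finitely many irreducible closed subvarieties of $R$, and $M_Z$ is a quotient of $M$ whose only associated prime is the ideal of $Z$. Let $T_Z$ be the largest subtorus of $T$ whose Lie algebra maps to zero in $M_Z$.

If $p=(\rho,t)\in Z(\Qbar)$, then $M_Z$ injects into its localization at $p$. By Proposition \ref{pointwise}, the identity component of $H_t$ is then contained in $T_Z$. In other words $t$ has finite order in $T/T_Z$. Hence every character of $T/T_Z$ pulls back to a regular function on $Z$ whose values on $Z(\Qbar)$ are all roots of unity. Such a function is constant, because a non-constant one takes all but finitely many values in $\Qbar$. We conclude that $w(Z)$ is contained in a torsion coset $F_Z$ of $T_Z$.

Let $\mc{F}$ be the set of the $F_Z$, and take $v$ and $u$ as in the statement. If $v$ is tangent to $F_Z$, then $[v]$ maps to zero in $M_Z\otimes\bb{C}$. If it is not, then $u$ vanishes on $Z_{\bb{C}}$, and some power of $u$ annihilates $M_Z\otimes\bb{C}$. So $u^e[v]=0$ in $M\otimes\bb{C}$ for large $e$, and this is the assertion.
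\end{proof}

\section{Moduli with varying weights}\label{sec.moduli}

\subsection{Compact groups}\label{sec.compact}

Let us first put a real structure on $R$, in a generality that will also cover the non-compact case.

\begin{assumptions}\label{real.structure}
Equip $\GL_n(\bb{C})$ with the complex conjugation whose fixed group is $\mathrm{U}(p,q)$, where $p+q=n$. We assume that $G\subseteq G'\subseteq\GL_n(\bb{C})$ are reductive (not necessarily connected), that $G$, $G'$ and $S$ are stable under this conjugation, and that $S(\bb{R})$ is compact.
\end{assumptions}

Reductive groups and homomorphisms between them are rigid, so $G'$ is conjugate to a group defined over $\Qbar$, and $G$ and $S$ are conjugate inside $G'$ to groups defined over $\Qbar$. These conjugations do not change the isomorphism class of $w\colon R_{\bb{C}}\to T_{\bb{C}}$ with its jump loci, so Theorem \ref{thm.lift} applies.

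The map $w$ has a real structure, and $T_c=T(\bb{R})$ is the compact torus $(\bb{R}/\bb{Z})^d$. Complex conjugation sends $\rho$ to a representation isomorphic to $\overline\rho^{\,\vee}$, so it permutes the jump loci.

\begin{lemma}\label{flows}
There is a rational decomposition of $T_c$ with the following property. Let $C$ be a cell, and let $V_C\subseteq\bb{R}^d$ be the vector space parallel to it. Then there are real algebraic vector fields $\xi_v$, for $v\in V_C$, defined on the part of $R(\bb{R})$ that lies over a neighborhood of $C$, such that:
\begin{itemize}
\item $\xi_v$ depends linearly on $v$, and $dw(\xi_v)=v$;
\item $\xi_v$ has a real-analytic local flow on $R(\bb{R})$, which preserves the jump loci;
\item if $G(\bb{R})$ is compact, then $\xi_v$ is invariant under conjugation by $G(\bb{R})$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\mc{F}$ as in Theorem \ref{thm.lift}, and a rational decomposition for which each $F\cap T_c$ with $F\in\mc{F}$ is a union of cells. A coset $F$ is defined by equations $\chi_i=\zeta_i$, where the $\chi_i$ are characters and the $\zeta_i$ are roots of unity. The real regular function
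$$
u_F=\sum_i(\chi_i-\zeta_i)(\chi_i^{-1}-\zeta_i^{-1})
$$
vanishes on $F$ and is positive on $T_c\setminus F$. Given $C$, let $u$ be the product of the $u_F$ over the cosets that do not contain $C$. Then $u$ is positive on $C$.

A vector $v\in V_C$ is tangent to every coset that contains $C$, so Theorem \ref{thm.lift} gives $\partial\in\Theta_{\bb{C}}$ with $dw(\partial)=u^ev$. This equation still holds if we replace $\partial$ by its real part and, when $G(\bb{R})$ is compact, by its average over $G(\bb{R})$. We set $\xi_v=u^{-e}\partial$ for $v$ in a basis of $V_C$, and extend by linearity.

To define the flow, embed the real scheme $R$ in an affine space and lift $\partial$ and $u$ to the polynomial ring. The lifted derivation preserves the ideal of $R$ and the ideals of the jump loci. Along an integral curve, the generators of each of these ideals satisfy a homogeneous linear differential equation. So they vanish identically as soon as they vanish at one point.
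\end{proof}

Now let $K\subseteq\mathrm{U}(n)$ be a compact Lie group. Let $K'$ be either $K$ or $\mathrm{U}(n)$, with a maximal torus $S_c$, and let $G$, $G'$ and $S$ be the complexifications of $K$, $K'$ and $S_c$. Invariant regular functions separate the orbits of a compact group, so the fiber of $R(\bb{R})\to T_c$ over $t$ is
$$
R_t=\{\rho\colon\Gamma\to K\mid\rho\circ\iota_j\text{ is conjugate to }t_j\text{ in }K'\text{ for all }j\}.
$$

\begin{thm}\label{thm.compact}
Let $X$ be a connected fs log scheme. There is a rational decomposition of $T_c$ such that, for every cell $C$ and every $t_0\in C$, there is a $K$-equivariant real-analytic isomorphism
$$
C\times R_{t_0}\simeq\{(\rho,t)\mid t\in C,\ \rho\in R_t\}
$$
over $C$. It is the identity over $t_0$, and the numbers $\dim H^i(X_{\log},\rho)$ are constant along each of the sections $C\times\{\rho_0\}$.

In particular the set $W=\{t\in T_c\mid R_t\neq\emptyset\}$ is a rational polyhedron, and the moduli spaces $R_t/K$ fall into finitely many homeomorphism types.
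\end{thm}

\begin{proof}
Take the decomposition of Lemma \ref{flows}. For $t\in C$, let $v=t-t_0\in V_C$ be the difference computed in $[0,1)^d$. An integral curve of $\xi_v$ that starts over $t_0$ stays, up to time $1$, over the segment from $t_0$ to $t$. This segment lies in $C$ and its preimage in $R(\bb{R})$ is compact, so the curve is defined up to time $1$.

The time one flow gives a $K$-equivariant map $R_{t_0}\to R_t$ that preserves the jump loci, and its inverse is the time one flow of $-\xi_v$. Solutions of analytic differential equations depend analytically on parameters and initial conditions, so these maps form the required isomorphism.

It follows that $W$ is a union of cells. It is closed because it is the image of the compact set $R(\bb{R})$.
\end{proof}

\begin{cor}\label{cor.dense}
The representations $\rho$ for which all the groups $\rho(\iota_jI_j)$ are finite are dense in $\Hom(\Gamma,K)$. In particular this finiteness holds for every $\rho$ that is isolated in $\Hom(\Gamma,K)/K$.

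Moreover there is an integer $N\geq1$ such that every $\rho\colon\Gamma\to K$ can be joined, by a real-analytic path along which the Betti numbers are constant, to a representation that is trivial on all the subgroups $\iota_j(NI_j)$.
\end{cor}

\begin{proof}
Take $K'=\mathrm{U}(n)$. Commuting unitary matrices are simultaneously diagonalizable, so every $\rho$ lies in some $R_{t_0}$. The torsion points are dense in the cell $C$ of $t_0$, and the first claim follows by moving along the section $C\times\{\rho\}$. For the second, choose a torsion point in each cell, and let $N$ be a common multiple of their orders.
\end{proof}

\subsection{Parabolic bundles}\label{sec.parabolic}

In this subsection and the next, $X$ is a smooth connected projective variety with a fixed polarization, and its log structure comes from a simple normal crossing divisor $D=D_1+\dots+D_m$. Then $\Gamma=\pi_1(U)$ for $U=X\setminus D$, and we let $I_j=\bb{Z}$ be generated by a loop $\gamma_j$ around $D_j$.

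A \emph{quasi-parabolic bundle} is a vector bundle $E$ on $X$ with a flag of subbundles in each $E|_{D_j}$, such that locally on $X$ all the flags are split by one frame of $E$. It becomes a parabolic bundle once we attach strictly increasing weights in $[0,1)$ to the steps of each flag. In rank $n$ we list the weights with their multiplicities and in any order, and regard them as a point
$$
t=(\alpha_{j,i})\in[0,1)^{mn}=T_c,
$$
where the weight $\alpha$ corresponds to the eigenvalue $e^{-2\pi\sqrt{-1}\alpha}$.

A parabolic bundle is \emph{flat} if it is slope polystable and both its parabolic degree and its parabolic $\mathrm{ch}_2$-number vanish. By the Bogomolov--Gieseker inequality and the Hodge index theorem, these numbers then vanish for each stable summand. We use the Kobayashi--Hitchin correspondence of \cite[Theorem 1.4]{Moc06} with zero Higgs field. It says that the flat parabolic bundles are exactly those of the form $E(\rho)$, for a unitary representation $\rho$ of $\Gamma$. Here $E(\rho)$ is Deligne's extension with residue eigenvalues in $[0,1)$, the weights are these eigenvalues, and the flags consist of the sums of the eigenspaces with eigenvalue at least a given number.

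\begin{thm}\label{thm.parabolic}
Fix the rank $n$. There is a rational decomposition of $T_c$ such that the set of quasi-parabolic bundles which are flat for the weight $t$ depends only on the cell that contains $t$.

The union of these sets is a bounded family. Furthermore, there is an integer $N$ such that each of its members is flat for some weights in $\frac1N\bb{Z}$, and so underlies a flat bundle on $\sqrt[N]{X}$.
\end{thm}

\begin{proof}
The parabolic degree of a saturated subsheaf $F\subseteq E$ has the form
\begin{equation}\label{pardeg}
\deg F+\sum_{j,i}\epsilon_{j,i}\,\alpha_{j,i}\deg D_j,\qquad\epsilon_{j,i}\in\{0,1\},
\end{equation}
with $\deg F\in\bb{Z}$. Only finitely many such functions of $t$ have a zero on $[0,1]^{mn}$. Take the decomposition of Theorem \ref{thm.compact} for $K=\mathrm{U}(n)$, and refine it so that all the functions \eqref{pardeg}, $\alpha_{j,i}$ and $\alpha_{j,i}-\alpha_{j,i'}$ have constant sign on each cell. Then the multiplicities and the order of the weights are constant on a cell $C$. Moreover, whether a quasi-parabolic bundle is polystable of parabolic degree zero does not depend on $t\in C$.

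Let us call \emph{type} of a quasi-parabolic bundle the following data: the Chern classes in rational cohomology of $E$ and of the graded pieces of the flags, and the ranks of the double graded pieces on the components of the intersections $D_j\cap D_{j'}$. The parabolic $\mathrm{ch}_2$-number is by definition a function of the type and of the weights (\cite[Section 3.1]{Moc06}).

When $(\rho,t)$ varies with $t\in C$, the eigenspaces of the local monodromies and the logarithms used in Deligne's construction vary continuously. Hence the $E(\rho)$ form a continuous family of bundles with flags, and their type is locally constant.

Suppose that $E$ is flat for $t_0\in C$, say $E=E(\rho_0)$, and take $t\in C$. Following the section $C\times\{\rho_0\}$ of Theorem \ref{thm.compact}, we find a flat parabolic bundle with weight $t$ and with the same type as $E$. So the parabolic $\mathrm{ch}_2$-number of $E$ vanishes for the weight $t$ as well. Since $E$ is still polystable of parabolic degree zero, it is flat for $t$. This proves the first claim.

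Now choose a rational point in each cell, and let $N$ be a common denominator. Parabolic bundles with weights in $\frac1N\bb{Z}$ are vector bundles on $\sqrt[N]{X}$ (\cite{BV}), and the last claim follows.

Finally, the real algebraic sets $R_t$ over the chosen points have finitely many connected components, so only finitely many types occur. By \eqref{pardeg} every subsheaf of a flat $E$ has degree at most $0$. Thus the bundles $E$ form a bounded family by \cite[Theorem 3.3.7]{HL}, and the flags are bounded too, being given by quotients with finitely many Hilbert polynomials.
\end{proof}

Recall that the graded pieces of the Hodge filtration on the cohomology of a unitary local system $\rho$ on $U$ are the groups $H^b(X,\Omega^a_X(\log D)\otimes E(\rho))$ (\cite{Tim}). They depend only on the vector bundle $E(\rho)$, so we obtain an analogue in arbitrary rank of the polytopes of \cite{Lib,Bud}.

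\begin{cor}
The weights of the unitary local systems of rank $n$ on $U$ with prescribed Hodge numbers form a finite union of cells.\qed
\end{cor}

\subsection{Real reductive groups}\label{sec.real}

Let $G(\bb{R})\subseteq\mathrm{U}(p,q)$ be the group of real points of a reductive algebraic subgroup. Every real reductive algebraic group has such an embedding, because $\GL_n(\bb{R})$ embeds in $\mathrm{U}(n,n)$. We take $G'=\GL_n$, and we let $S$ be the diagonal torus.

\begin{thm}\label{thm.real}
Let $W\subseteq T_c=(\mathrm{U}(1)^n)^m$ be the set of $t$ for which there is a representation $\rho\colon\pi_1(U)\to G(\bb{R})$ such that $\rho(\gamma_j)$ has eigenvalues $t_j$ for all $j$. Then $W$ is a rational polyhedron.
\end{thm}

The flows of Lemma \ref{flows} need not be complete anymore, and we have to show that the weights in $W$ can be realized without going to infinity. Denote by $\mc{X}$ the set of complex points of the character variety $\Hom(\Gamma,\GL_n)/\!\!/\GL_n$.

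\begin{lemma}\label{bounded}
There is a compact subset $\Omega\subseteq\mc{X}$ such that every $t\in W$ is realized by a representation $\Gamma\to G(\bb{R})$ whose character lies in $\Omega$.
\end{lemma}

For the proof we recall four facts about harmonic bundles.
\begin{enumerate}
\item[(a)] A semisimple local system on $U$ has a tame pure imaginary pluri-harmonic metric. Any two of these differ by a flat self-adjoint automorphism (\cite{JZ}, \cite[Chapter 25]{Moc07}).
\item[(b)] A regular filtered Higgs bundle on $(X,D)$ has an adapted pluri-harmonic metric if and only if it is polystable with trivial characteristic numbers. Any two of these differ by a parallel automorphism that commutes with the Higgs field (\cite[Theorem 1.4]{Moc06}).
\item[(c)] On a punctured curve, the functors from tame harmonic bundles to filtered Higgs bundles and to filtered local systems are fully faithful, and they commute with tensor products and duals. A Higgs weight $\alpha$ with residue eigenvalue $b+\sqrt{-1}c$ corresponds to the weight $-2b$ of the local system, with monodromy eigenvalue $\exp(-2\pi\sqrt{-1}\alpha+4\pi c)$ (\cite{Sim90}). ``Pure imaginary'' means that $b=0$.
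\item[(d)] Consider a harmonic bundle on a disc, whose Higgs field has eigenvalues bounded by $1$. On a smaller concentric disc, the norm of the Higgs field is bounded in terms of the rank and the two radii (Simpson's estimate, see \cite[Section 2.1]{Moc16}).
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{bounded}]
Let $Y\subseteq U$ be the open part of a general complete intersection curve. Then $\pi_1(Y)\to\Gamma$ is surjective, and each $\gamma_j$ is conjugate to a loop around a puncture of $Y$. Fix loops that generate $\pi_1(Y)$. Cover them by finitely many coordinate discs, each contained in a larger concentric disc that is relatively compact in $Y$.

Let $\rho\colon\Gamma\to G(\bb{R})$ realize $t$. Passing to the closed orbit in the closure of its $G(\bb{R})$-orbit does not change the eigenvalues, so we can assume that the complex Zariski closure $H\subseteq G$ of $\rho(\Gamma)$ is reductive (\cite{Ric}). Let $E$ be the corresponding flat bundle, and let $\Phi$ be its flat Hermitian form of signature $(p,q)$.

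Take a metric $h$ as in (a), and write $\Phi=h(J\cdot,\cdot)$ with $J$ self-adjoint. The metric $h(J\cdot,J\cdot)$ is obtained from the dual metric through $\Phi$, so $J^2$ is flat by (a). Replacing $h$ by $h(|J|\cdot,\cdot)$, we can assume that $J^2=1$. Write the flat connection as $\nabla+\Psi$, with $\nabla$ unitary and $\Psi=\theta+\theta^\dagger$ self-adjoint. Flatness of $\Phi$ reads
$$
\nabla J=J\Psi+\Psi J .
$$
The left side anticommutes with $J$ and the right side commutes with it, so both vanish. Thus $J$ is an automorphism of the filtered holomorphic bundle underlying the Higgs bundle, and $J\theta=-\theta J$.

For $\varepsilon>0$, the same filtered bundle with the Higgs field $\varepsilon\theta$ has an adapted pluri-harmonic metric $h_\varepsilon$, by (b). A metric is pluri-harmonic for $\varepsilon\theta$ if and only if it is so for $-\varepsilon\theta$, hence $J^*h_\varepsilon$ is another such metric. By the uniqueness in (b), so is the sum $h_\varepsilon+J^*h_\varepsilon$. We can therefore assume that $J$ is self-adjoint for $h_\varepsilon$. Then $J$ is parallel for the Chern connection of $h_\varepsilon$, and it anticommutes with the Higgs field and with its adjoint. Consequently the monodromy $\rho_\varepsilon$ of the new harmonic bundle preserves the form $h_\varepsilon(J\cdot,\cdot)$.

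Let us restrict to $Y$ and apply (c). The metric $h$ is pure imaginary and the eigenvalues of the $\rho(\gamma_j)$ have modulus one, so the residues of $\theta$ are nilpotent. The same is then true of $\varepsilon\theta$. Hence $\rho_\varepsilon$ has the same local eigenvalues as $\rho$, and both filtered local systems have trivial filtrations.

It follows that the invariant tensors of $\rho_\varepsilon$ are the morphisms of filtered Higgs bundles from the trivial object to $E^{\otimes b}\otimes(E^\vee)^{\otimes b'}$, for $b,b'\geq0$, and these do not depend on $\varepsilon$. A reductive group is the stabilizer of its invariant tensors, so $\rho_\varepsilon(\Gamma)\subseteq H$. These tensors are also morphisms of harmonic bundles, so their set is stable under taking adjoints. Hence $H$ is self-adjoint with respect to both $h$ and $h_\varepsilon$.

On the fiber at the base point write $h_\varepsilon=h(g\cdot,\cdot)$, with $g$ positive and self-adjoint. Then $g$ commutes with $J$. It also normalizes $H$, because the two adjunctions differ by conjugation by $g$. The positive square root $g^{1/2}$ lies in the Zariski closure of the group generated by $g$, so it has the same two properties. The representation
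$$
\rho'_\varepsilon=g^{1/2}\rho_\varepsilon g^{-1/2}
$$
therefore takes values in $H\cap\mathrm{U}(p,q)\subseteq G(\bb{R})$, and it realizes $t$.

Finally, choose $\varepsilon$ so small that the eigenvalues of $\varepsilon\theta$ are bounded by $1$ on the larger discs. By (d), the $h_\varepsilon$-norm of $\varepsilon\theta$ along our loops is bounded independently of $\rho$ and $t$. So are the $h_\varepsilon$-norms of the holonomies of these loops and of their inverses. This confines the character of $\rho'_\varepsilon$ to a fixed compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.real}]
Let us first show that $W$ is closed. If $\Gamma$ has $b$ generators, then $\Hom(\Gamma,G(\bb{R}))$ is a closed invariant subset of $G(\bb{R})^b$. The image of such a subset in the complex quotient $G^b/\!\!/G$ is closed for the Euclidean topology (\cite[Sections 6 and 7]{RS}), and the morphism $G^b/\!\!/G\to\GL_n^b/\!\!/\GL_n$ is finite (\cite{Vin}). Thus the characters of the representations in $G(\bb{R})$ form a closed subset of $\mc{X}$, whose intersection with $\Omega$ is compact. The characteristic polynomials of the $\gamma_j$ are continuous functions on $\mc{X}$, so $W$ is closed by Lemma \ref{bounded}.

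Now let $C$ be a cell of the decomposition of Lemma \ref{flows}, and let $(\rho,t)\in R(\bb{R})$ with $t\in C$. For small $v\in V_C$ the integral curve of $\xi_v$ through this point exists up to time $1$, and it ends over $t+v$. So $W\cap C$ is open in $C$. It is also closed in $C$, and hence it is either empty or equal to $C$.
\end{proof}

\subsection{Examples}\label{sec.examples}

We conclude by showing that Theorem \ref{thm.compact} depends on the algebraicity of $X$, and that its description of $W$ cannot be improved. Here $K=\mathrm{SU}(2)$, and we say that an element has \emph{angle} $\alpha\in\bb{R}/\bb{Z}$ if its eigenvalues are $e^{\pm2\pi\sqrt{-1}\alpha}$.

\begin{example}\label{knot}
Let $\Gamma$ be the group of the figure-eight knot, and let $I=\bb{Z}^2$ be the fundamental group of the boundary torus. The irreducible representations in $\mathrm{SU}(2)$ sweep out an arc of values of the angle $\alpha$ of the meridian. By the formula for the $A$-polynomial (\cite{CCGLS}), the angle $\beta$ of the longitude satisfies
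$$
\cos2\pi\beta=\cos8\pi\alpha-\cos4\pi\alpha-1 .
$$
So the set of weights is not a polyhedron.
\end{example}

\begin{prop}\label{universal}
Let $\Pi\subseteq\bb{R}^r$ be a non-empty finite union of compact rational polytopes. For all sufficiently large $N$ there is a connected projective curve $X$, with a log structure that has a global chart and a local monodromy group of rank $r+1$, such that the set of weights for $\mathrm{SU}(2)$ satisfies
$$
W\subseteq(\bb{R}/\bb{Z})^r\times\tfrac1N\bb{Z}/\bb{Z}\qquad\text{and}\qquad W\cap\bigl((\bb{R}/\bb{Z})^r\times\{\tfrac1N\}\bigr)=\tfrac1N\Pi\times\{\tfrac1N\}.
$$
\end{prop}

\begin{proof}
Write $\Pi=\Pi_1\cup\dots\cup\Pi_s$ with each $\Pi_j$ convex. Let $P\subseteq\bb{R}^r\times\bb{R}^s$ be the convex hull of the sets $\Pi_j\times\{e_j\}$, where the $e_j$ are the standard basis vectors. Then $\Pi$ is the projection of $P\cap(\bb{R}^r\times\bb{Z}^s)$.

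Set $d=r+s+1$. Since $P$ is bounded and rational, we can write
$$
P=\{z\mid |f_i(z,1)|\leq2m_i\text{ for all }i\},
$$
for finitely many integral linear forms $f_i$ on $\bb{R}^d$ and positive integers $m_i$. We include the first $d-1$ coordinates among the $f_i$, so that the corresponding inequalities define a box containing $P$. Take $N$ such that, for all $i$, we have $N>4m_i$ and $N>2|f_i(z,1)|$ on this box.

Consider the following conditions on $\vartheta=(y,y',\delta)\in(\bb{R}/\bb{Z})^r\times(\bb{R}/\bb{Z})^s\times\bb{R}/\bb{Z}$.
\begin{itemize}
\item We have $N\delta=0$, and $Ny'_j=0$ for all $j$.
\item For every $i$ there are three elements of $\mathrm{SU}(2)$ with product $1$ and with angles $m_i\delta$, $m_i\delta$ and $f_i(\vartheta)$.
\end{itemize}
The products of two elements of angle $\alpha\in[0,\frac14]$ have exactly the angles in $[-2\alpha,2\alpha]$. So for $\delta=\frac1N$ the second condition says that $(y,y')\in\frac1NP$, and the two conditions together cut out $\frac1N(P\cap(\bb{R}^r\times\bb{Z}^s))$.

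Each of the conditions asks for an $\mathrm{SU}(2)$-local system on a sphere with one or three punctures. The angles at the punctures are prescribed by integral linear forms in $\vartheta$, that is, by elements of $\bb{Z}^d$. Identify $\bb{Z}^d$ with $\bb{Z}^{d+1}/\bb{Z}(1,\dots,1)$ by means of the first $d$ basis vectors, and lift each of these elements to a vector with positive entries. For each condition take a copy of $\bb{P}^1$, with marked points labelled by these vectors. Take one more copy with a single marked point, labelled by $(1,\dots,1)$.

Let $X$ be the seminormal curve obtained by gluing all the marked points to one point $x$. For $1\leq b\leq d+1$ let $D_b$ be an effective Cartier divisor supported at $x$, whose multiplicity on each branch is the $b$-th entry of the label. These divisors define a chart $\bb{N}^{d+1}\to\Div(X)$. The space $X_{\log}$ is obtained from the torus $(S^1)^{d+1}$ over $x$ by attaching the real oriented blow-ups of the lines, each boundary circle being glued along a loop in the class given by its label.

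Commuting elements of $\mathrm{SU}(2)$ lie in a common maximal torus, so a local system on the fiber over $x$ is given by a homomorphism $\bb{Z}^{d+1}\to\bb{R}/\bb{Z}$, up to sign. It extends to $X_{\log}$ if and only if it kills $(1,\dots,1)$ and the resulting $\vartheta\in(\bb{R}/\bb{Z})^d$ satisfies the conditions above. It remains to take for $I$ the sublattice spanned by the basis vectors that correspond to $y$ and $\delta$.
\end{proof}

\end{document}
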